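# Critical sets of the fractional perimeter are balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sets with prescribed nonlocal mean curvature, where the equation is understood through inner variations, in the viscosity sense, or pointwise almost everywhere. Weak solutions are shown to be viscosity solutions and to coincide with pointwise solutions. Their boundaries are locally Lipschitz graphs outside a closed set of dimension at most $n-2$, and this bound is optimal. As a consequence, balls are the only volume-constrained critical points of the fractional perimeter among all sets of finite measure and finite fractional perimeter.

## 1. Introduction

The subject of this paper is the equation

$$H_E(x):={\rm P.V.}\int_{\mathbb R^n}\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\,dy=h(x),\qquad x\in\partial E\cap\Omega, \tag{1.1}$$

where $n\ge2$, $s\in(0,1)$, $\Omega$ is open and $h$ is locally Lipschitz. Formally, it is the Euler–Lagrange equation of $P(E)-\int_Eh$, where

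$$P(E)=\int_E\int_{E^c}\frac{dy\,dx}{|x-y|^{n+s}}$$

is the fractional perimeter. The equation can be read in three ways.

1. *Weak* solutions (Definition 1) are critical with respect to flows of smooth vector fields. This notion makes sense on the whole energy class.
2. *Viscosity* solutions (Definition 2) satisfy an inequality at each point where a ball touches the boundary.
3. *Pointwise* solutions (Definition 3) have locally finite classical perimeter and satisfy (1.1) almost everywhere on the boundary.

For the fractional $p$-Laplacian with $p>1$, the relation between weak and viscosity solutions was settled by Korvenpää, Kuusi and Lindgren [18]. The situation for (1.1) is different, since weak solutions need not minimize anything and obey no comparison principle.

Our main result is Alexandrov's theorem with no regularity assumption.

**Theorem 1.1.** *Let $0<|E|<\infty$ and $P(E)<\infty$. If $E$ is a weak solution of $H_E=\lambda$ in $\mathbb R^n$ for a constant $\lambda$, then $E$ is a ball, up to a null set.*

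It follows from two local results.

**Theorem 1.2.** *A set is a weak solution of (1.1) if and only if it is a pointwise solution. Every such set is a viscosity solution.*

**Theorem 1.3.** *Let $E$ be a weak solution of (1.1). There is a relatively closed set $\Sigma\subset\partial E\cap\Omega$ such that $E$ is a Lipschitz subgraph near every point of $(\partial E\cap\Omega)\setminus\Sigma$. Compact subsets of $\Sigma$ have upper Minkowski dimension at most $n-2$.*

The bound $n-2$ is attained by $\{x_1x_2>0\}$; see Remark 2.1. We do not claim that every viscosity solution is a weak solution.

From [18] we take the mechanism of their comparison principle. After doubling the variables, the principal values exist at both contact points without any regularization. Translation invariance turns their difference into a single integral with a signed integrand, and the contradiction comes from its strict positivity. In Theorem 4.2 we use this to compare a set with its own translates, and obtain that flat solutions are Lipschitz graphs.

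To get there, we must first pass from weak to viscosity solutions. The new tool for this is Lemma 3.3: stretching space in one direction, however unevenly, cannot decrease $P$.

### 1.1. Some known results

Balls are the only minimizers of $P$ at fixed volume [16]. Bounded sets with constant nonlocal mean curvature were shown to be balls by Ciraolo, Figalli, Maggi and Novaga [13] and by Cabré, Fall, Solà-Morales and Weth [6]. Both papers use moving planes and require at least a $C^{1,\alpha}$ boundary with $\alpha>s$. Bucur and Fragalà [5] treat rough sets for locally integrable kernels, which excludes (1.1).

For the classical perimeter, the regularity assumption was removed by Delgadino and Maggi [14]. There, finite unions of equal balls are also critical. We are not aware of an earlier fractional counterpart of their theorem.

Caffarelli, Roquejoffre and Savin [7] proved the viscosity inequalities and improvement of flatness for minimizers. Caselli, Florit-Simon and Serra [10] obtained the viscosity property for limits of Allen–Cahn solutions of bounded index. Moy [20] proved improvement of flatness for sets whose curvature is bounded in the viscosity sense. Thus Theorem 4.2 is a short proof of a known type of result.

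General weak solutions were studied by Millot, Sire and Wang [19], who established monotonicity, clearing-out and compactness, and showed that the boundary has Minkowski dimension $n-1$. Wang, Wei and Wu [21] proved perimeter estimates for stationary sets. To our knowledge, neither the viscosity property nor a regularity theorem in the spirit of Allard [1] was known in this class.

Several other ideas below are borrowed:

- the concave modulus in Theorem 4.2 is that of Ishii and Lions [17], used for the fractional $p$-Laplacian in [2];
- the positivity in Lemma 3.3 rests on reflection positivity, as in [15];
- Lemmas 5.1 and 5.2 are essentially in [7, 19], and are proved here for completeness;
- the covering in Proposition 5.1 is due to Cheeger and Naber [11];
- the last step is the infinitesimal form of continuous Steiner symmetrization [4, 9].

Section 2 contains the definitions, and Section 3 the auxiliary estimates. The two touching arguments are in Section 4. Section 5 estimates the singular set, and the theorems are proved in Section 6.

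## 2. Definitions and notation

**General notation.** We write $x=(x',x_n)$ and denote balls in $\mathbb R^{n-1}$ by $B'_r$. We set

$$K(z)=|z|^{-n-s},\qquad \sigma_E=\chi_{E^c}-\chi_E .$$

Sets are measurable, and are identified when they differ by a null set. The closed set ${\rm spt}\,E$ consists of the points $x$ with $|E\cap B_r(x)|>0$ for all $r>0$, and

$$\partial E={\rm spt}\,E\cap{\rm spt}\,E^c.$$

A connected open set that misses $\partial E$ lies either in $E$ or in $E^c$.

**First variation.** Let $P(E;D)$ be the integral of $K(x-y)$ over $(E\times E^c)\setminus(D^c\times D^c)$. For a symmetric kernel $k$ and a Lipschitz field $X$, put

$$D_Xk(x,y)={\rm div}_x\big(k(x,y)X(x)\big)+{\rm div}_y\big(k(x,y)X(y)\big).$$

This is the derivative of $k\,dx\,dy$ along the flow of $X$ acting on both variables, so it commutes with changes of variables. For $k=K(x-y)$ we have

$$D_XK=({\rm div}X(x)+{\rm div}X(y))K+(X(x)-X(y))\cdot\nabla K,\qquad |D_XK|\le C\,{\rm Lip}(X)K .$$

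The derivative of the fractional perimeter along the flow is

$$\delta P(E)[X]=\int_E\int_{E^c}D_XK\,dy\,dx.$$

**Notions of solutions.** Put

$$H_E^\rho(x)=\int_{|z|>\rho}\sigma_E(x+z)K(z)\,dz,\qquad M_E(x)=\int_{\mathbb R^n}|\sigma_E(x+z)+\sigma_E(x-z)|K(z)\,dz.$$

Then $H_E=\lim_{\rho\to0}H_E^\rho$, and the limit exists wherever $M_E<\infty$.

**Definition 1.** A set $E$ is a *weak solution* of (1.1) if $P(E;D)<\infty$ for all $D\Subset\Omega$ and

$$\delta P(E)[X]=\int_E{\rm div}(hX)\,dx\qquad\text{for all }X\in C_c^\infty(\Omega;\mathbb R^n).$$

By mollification, compactly supported Lipschitz fields are then admissible too.

**Definition 2.** A set $E$ is a *viscosity solution* of (1.1) if the following holds for every ball $B$ and every $x\in\partial B\cap\partial E\cap\Omega$. If $B\subset E^c$, then $H_E(x)\le h(x)$. If $B\subset E$, then $H_E(x)\ge h(x)$.

The principal value exists at such points by Lemma 3.2.

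**Definition 3.** A set $E$ is a *pointwise solution* of (1.1) if it has locally finite perimeter in $\Omega$, the function $M_E$ is locally $\mathcal H^{n-1}$-integrable on the reduced boundary $\partial^*E\cap\Omega$, and $H_E=h$ there $\mathcal H^{n-1}$-almost everywhere.

**Regularization.** Let $K_\delta(z)=(|z|^2+\delta^2)^{-(n+s)/2}$ and $N_\delta=\sigma_E*K_\delta$. For compactly supported $X$, Fubini's theorem gives $\int_E\int_{E^c}D_XK_\delta=\int_E{\rm div}(N_\delta X)$. Hence, by dominated convergence,

$$\delta P(E)[X]=\lim_{\delta\to0}\int_E{\rm div}(N_\delta X)\,dx. \tag{2.1}$$

Moreover $|N_\delta|\le M_E$, and $N_\delta\to H_E$ wherever $M_E<\infty$.

**Remark 2.1.** Let $E=\{x_1x_2>0\}$. Reflection in either face exchanges $E$ and $E^c$, so $N_\delta=0$ on $\partial E$. By (2.1), $E$ is a weak solution with $h=0$.

**Localization.** Suppose that $F$ agrees with a weak solution $E$ in an open set $D\subset\Omega$. By (2.1), $F$ is a weak solution in $D$ with right-hand side

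$$h(x)+\int_{D^c}(\sigma_F-\sigma_E)(y)K(x-y)\,dy. \tag{2.2}$$

The added term is smooth in $D$ and equals $H_F-H_E$. Taking $F=E\cap D$ with $D\Subset\Omega$ a ball, we may assume in local statements that $E$ is bounded and $P(E)<\infty$.

## 3. Auxiliary tools

### 3.1. An algebraic inequality

For a triple $f=(f_+,f_0,f_-)\in\{0,1\}^3$, set

$$\theta(f)=(2f_0-1)|f_+-f_0|\,|f_--f_0|.$$

For two triples, set

$$Q(f,g)=|f_0-g_+|+|f_0-g_-|+|g_0-f_+|+|g_0-f_-|-|f_+-g_-|-|f_--g_+|.$$

**Lemma 3.1.** *We have $Q(f,g)\ge2\theta(f)\theta(g)$ and $|\theta(f)\theta(g)|\le|f_0-g_+|+|f_+-g_-|$.*

*Proof.* Let $p=|f_+-f_0||g_--g_0|$ and $q=|f_--f_0||g_+-g_0|$. Both belong to $\{0,1\}$.

If $f_0=g_0$, then $Q=2(p+q)$ and $\theta(f)\theta(g)=pq$. If $f_0\ne g_0$, then $Q=2(1-p-q)$ and $\theta(f)\theta(g)=-pq$. The first claim follows in both cases, in the second because $(1-p)(1-q)\ge0$.

If $pq=1$, then $f_0\neq g_+$ in the first case and $f_+\ne g_-$ in the second. This gives the other claim. ∎

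### 3.2. Principal values

The next lemma is the geometric version of the existence part of [18, Proposition 3.1].

**Lemma 3.2.** *Let $B\subset E^c$ be a ball of radius $R$ and let $x\in\partial B$. Then $H_E(x)$ exists in $(-\infty,+\infty]$, and*

$$H_E^\rho(x)\le H_E(x)+C\rho^{1-s}/R\qquad\text{for all }\rho>0.$$

*Proof.* Let $\nu$ be the normal to $B$ at $x$. We have $\sigma_E(x+z)+\sigma_E(x-z)\ge0$ unless both points $x\pm z$ lie outside $B$, which forces $|z\cdot\nu|\le|z|^2/(2R)$. The integral of $K$ over the part of this region inside $B_\rho$ is at most $C\rho^{1-s}/R$. On the remaining region, monotone convergence applies. ∎

### 3.3. Stretching

**Lemma 3.3.** *Let $G$ be bounded, with $P(G)<\infty$.*

(i) *If $\phi$ is Lipschitz and nondecreasing, then $\delta P(G)[\phi(x_n)e_n]\ge0$.*

(ii) $\delta P(G)[x_ne_n]\ge(1-s)P(G)$.

*Proof.* (i) Write $\chi=\chi_G$, and let $\kappa(z',t)=-\partial_tK(z',t)$, which is positive for $t>0$. Fubini's theorem gives

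$$\delta P(G)[\phi(x_n)e_n]=\int\phi'(t)T(t)\,dt,$$

where

$$T(t)=\int_{\mathbb R^{n-1}}\int_{\mathbb R^n}|\chi(x',t)-\chi(y)|\,K((x',t)-y)\,dy\,dx'-\iint_{x_n>t>y_n}|\chi(x)-\chi(y)|\,\kappa(x-y)\,dx\,dy .$$

Each of the two terms has integral in $t$ at most $CP(G)$. Fix $t$ for which both are finite.

On $(\mathbb R^{n-1}\times(0,\infty))^2$ consider the symmetric measure

$$d\pi=\kappa(x'-y',a+b)\,dx'\,da\,dy'\,db.$$

Put $f=(\chi(x',t+a),\chi(x',t),\chi(x',t-a))$, and define $g$ in the same way from $(y',b)$. Since $K(z',b)=\int_0^\infty\kappa(z',a+b)\,da$, we have

$$T(t)=\int\big(|f_0-g_+|+|f_0-g_-|-|f_+-g_-|\big)\,d\pi=\frac12\int Q(f,g)\,d\pi .$$

By Lemma 3.1, the product $\theta(f)\theta(g)$ is $\pi$-integrable, and $T(t)\ge\int\theta(f)\theta(g)\,d\pi$.

It remains to see that $\pi$ is positive definite. For $t>0$ we have, with $c>0$,

$$\kappa(z',t)=c\int_{\mathbb R^{n-1}}\int_0^\infty e^{iz'\cdot\xi-t\sqrt{|\xi|^2+\mu^2}}\,\mu^{1+s}\,d\mu\,d\xi. \tag{3.1}$$

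To check this, insert

$$e^{-t\sqrt\gamma}=\frac{t}{2\sqrt\pi}\int_0^\infty r^{-3/2}e^{-t^2/(4r)-r\gamma}\,dr$$

and compute the Gaussian integrals in $\xi$ and $\mu$. The result is a positive multiple of $t(|z'|^2+t^2)^{-(n+s+2)/2}$, as is $\kappa$.

If $v$ is real, bounded and compactly supported in $\mathbb R^{n-1}\times(0,\infty)$, then (3.1) expresses $\int v(x',a)v(y',b)\,d\pi$ as an integral of squared moduli. Truncating $\theta(f)$ and using dominated convergence, we obtain $T(t)\ge0$.

(ii) We have $P(G)=c\int|\xi|^s|\widehat{\chi_G}|^2\,d\xi$. The image of $G$ under $(x',x_n)\mapsto(x',(1+t)x_n)$ therefore has fractional perimeter

$$c(1+t)\int\big(|\xi'|^2+(1+t)^{-2}\xi_n^2\big)^{s/2}|\widehat{\chi_G}|^2\,d\xi.$$

Its derivative at $t=0$ is $c\int(1-s\xi_n^2/|\xi|^2)|\xi|^s|\widehat{\chi_G}|^2\,d\xi\ge(1-s)P(G)$. ∎

### 3.4. Lipschitz graphs

For $x\in\partial E$, let $r_E(x)$ be the supremum of the radii $r\le1$ such that, after a rotation, $E$ agrees in $B_r(x)$ with the subgraph of a $2$-Lipschitz function. We set $r_E(x)=0$ if there is no such radius. The function $r_E$ is $1$-Lipschitz on $\partial E$.

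**Lemma 3.4.** *Let $E$ be a weak solution in $B_r(x_0)$ with $|h|+|\nabla h|\le L$, where $x_0\in\partial E$ and $r<r_E(x_0)$. Then*

$$\int_{\partial E\cap B_{r/10}(x_0)}(1+M_E)\,d\mathcal H^{n-1}\le C(n,s,L)\,r^{n-1-s}.$$

*Proof.* We may take $x_0=0$ and $r=1$. Then $E$ agrees in $B_1$ with the subgraph $F$ of a $2$-Lipschitz function $u$ on $\mathbb R^{n-1}$, with $u(0)=0$ and $|u|\le1$. By (2.2), $F$ is a weak solution whose right-hand side $h_F$ has bounded Lipschitz norm in $B_{3/4}$.

Let $\varphi$ be Lipschitz and supported in $B'_{1/4}$. Apply (2.1) to a field that equals $\varphi(x')e_n$ on the graph. Integrating in the vertical variable and symmetrizing, we get

$$\frac12\iint g\big(\xi-\zeta,u(\xi)-u(\zeta)\big)(\varphi(\xi)-\varphi(\zeta))\,d\xi\, d\zeta=\int f\varphi\,d\xi,$$

where $g(z',t)=2\int_0^tK(z',\vartheta)\,d\vartheta$ and $f(\xi)=h_F(\xi,u(\xi))$.

For $|k|<1/100$ put $w=u(\cdot+k)-u$, so that $|w|\le2|k|$. Subtracting the equation from its translate gives

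$$\iint b(\xi,\zeta)(w(\xi)-w(\zeta))(\varphi(\xi)-\varphi(\zeta))\,d\xi\,d\zeta=\int(f(\cdot+k)-f)\varphi\,d\xi$$

for $\varphi$ supported in $B'_{1/5}$. The kernel $b$ is comparable to $|\xi-\zeta|^{-n-s}$, because $u$ is Lipschitz.

Take $\varphi=\eta^2w$, where $\eta$ is a cutoff equal to $1$ on $B'_{1/8}$. The product of the two differences on the left equals

$$(\eta w(\xi)-\eta w(\zeta))^2-w(\xi)w(\zeta)(\eta(\xi)-\eta(\zeta))^2.$$

Thus $[\eta w]_{H^{(1+s)/2}(\mathbb R^{n-1})}\le C|k|$. Taking one more difference with increment $k$, we obtain

$$\int_{B'_{1/10}}|\Delta_k^2u|\,d\xi\le C|k|^{(3+s)/2},\qquad \Delta_k^2u=u(\cdot+k)+u(\cdot-k)-2u.$$

Finally, let $x$ lie on the graph. For fixed $z'$, the sum $\sigma_F(x+z)+\sigma_F(x-z)$ vanishes for $z_n$ outside an interval of length $|\Delta^2_{z'}u(x')|$. Hence

$$M_E(x)\le C+2\int_{|k|<1/100}|\Delta_k^2u(x')|\,|k|^{-n-s}\,dk\qquad\text{on }\partial E\cap B_{1/10}.$$

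Integrating in $x'$ proves the lemma, since $(3+s)/2>1+s$. ∎

## 4. Touching and comparison

**Theorem 4.1.** *Every weak solution of (1.1) is a viscosity solution.*

*Proof.* Passing to $E^c$ changes the signs of $H_E$ and $h$, so it suffices to treat an exterior ball. After localizing, moving and rescaling, we may assume that $E$ is bounded, $P(E)<\infty$, $0\in\partial E\cap\Omega$ and $B_1(e_n)\subset E^c$. Suppose that $H_E(0)>h(0)$.

*Step 1: inversion.* Let $\Psi(x)=e_n+(x-e_n)/|x-e_n|^2$ and $F=\Psi(E)$. Then

$$\Psi(0)=0,\qquad F\subset B_1(e_n)=\{|x|^2<2x_n\},$$

and $F$ stays away from the pole $e_n$. The inversion transforms $K(x-y)\,dx\,dy$ into $\widetilde K\,dx\,dy$, where

$$\widetilde K(x,y)=w(x)w(y)K(x-y),\qquad w(x)=|x-e_n|^{s-n}.$$

In particular $P(F)<\infty$. For Lipschitz fields $X$ supported near $0$,

$$\int_F\int_{F^c}D_X\widetilde K=\int_F{\rm div}(\tilde hX),\qquad \tilde h=|x-e_n|^{-2n}\,h\circ\Psi. \tag{4.1}$$

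For small $\tau>0$ we set

$$X=(\tau-x_n)_+e_n,\qquad A=F\cap\{x_n<\tau\}\subset B_{\sqrt{2\tau}},$$

$$m(\tau)=|A|,\qquad\beta(\tau)=\int_A(\tau-x_n)^{-s}\,dx.$$

Since $0\in\partial E$, we have $m(\tau)>0$. Also $P(A)\le P(F)+C\beta(\tau)<\infty$.

Identity (4.1) holds for this $X$. Indeed, if $\zeta$ is a cutoff equal to $1$ near $0$, then for small $\tau$ the field $(1-\zeta)X$ vanishes near $\overline{B_1(e_n)}$. Its contribution is the integral of a divergence in $y$ over $\mathbb R^n$, which is zero.

*Step 2: reduction to $A$.* For a set $G$ with $G\cap\{x_n<\tau\}=A$, define

$$I(G,k)=\int_A\int_{A^c}\sigma_G(y)\,D_Xk(x,y)\,dy\,dx.$$

Suppose that $(G,k)=(F,\widetilde K)$, or that $k=K$ and $G$ is bounded with $P(G)<\infty$. We claim that

$$\int_G\int_{G^c}D_Xk=I(G,k). \tag{4.2}$$

If $x_n>\tau$, then $D_Xk(x,\cdot)$ is a divergence with integral zero, and it vanishes on $G\setminus A$. So the integral over $(G\setminus A)\times G^c$ equals minus the integral over $(G\setminus A)\times A$. By symmetry this gives (4.2).

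From (4.1) and (4.2) we get, as $\tau\to0$,

$$I(F,\widetilde K)=-(h(0)+o(1))\,m(\tau). \tag{4.3}$$

*Step 3: a flat model.* Fix $\rho\in(0,1/2)$ and let $\tau<\rho^2/8$. Put

$$G=(F\cap B_\rho)\cup(\{x_n>\tau\}\setminus B_\rho),\qquad S=-I(G,K).$$

We claim that

$$S\ge0,\qquad S\ge(1-s)P(A)-C\beta(\tau). \tag{4.4}$$

For the first inequality, apply Lemma 3.3(i) and (4.2) to $G\cap B_R$, and let $R\to\infty$.

For the second, let $Y=(\tau-x_n)e_n$, $x\in A$ and $y\in A^c$. If $y_n<\tau$, then $\sigma_GD_XK=D_YK$. If $y_n>\tau$, both expressions are bounded by $CK$, and $\int_{y_n>\tau}K(x-y)\,dy=C(\tau-x_n)^{-s}$. Thus $S\ge-\delta P(A)[Y]-C\beta(\tau)$, and Lemma 3.3(ii) applies.

*Step 4: the error.* We estimate $I(F,\widetilde K)-I(G,K)$, with constants independent of $\rho$ and $\tau$.

First let $x\in A$ and $y\in B_\rho$, where $\sigma_F=\sigma_G$. We have $|w(x)-1|\le C\tau$, because $0<x_n<\tau$ and $|x|^2<2\tau$. Also $|X(x)|\le\tau$ and $|X(y)|\le\tau+|x-y|$. Therefore

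$$|D_X(\widetilde K-K)|\le C(\tau+|x-y|)K(x-y).$$

This region contributes at most $C\tau P(A)+C\rho^{1-s}m(\tau)$.

Next let $|y|>\rho$. The terms containing ${\rm div}_y$ are supported where $\sigma_F=\sigma_G=1$. By the divergence theorem, their integral in $y$ is bounded by

$$\int_{\partial B_\rho}|\widetilde K-K|\,|X|\,d\mathcal H^{n-1}\le C\rho^{1-s}.$$

As $\tau\to0$, the integral in $y$ of the terms containing ${\rm div}_x$ converges, uniformly in $x\in A$, to

$$-\int_{|y|>\rho}\sigma_F\,wK\,dy-\int_{|y|>\rho}{\rm sign}(y_n)K\,dy=-\int_{\Psi(B_\rho^c)}\sigma_EK\,dy .$$

Since $|\Psi(y)|=\rho+O(\rho^2)$ on $\partial B_\rho$, this equals $-H_E^\rho(0)+O(\rho^{1-s})$.

Combining these estimates with (4.3) gives

$$S+\big(H_E^\rho(0)-h(0)-C\rho^{1-s}-o(1)\big)m(\tau)\le C\tau P(A).$$

By our assumption we can fix $\rho$ and $\eta>0$ so that, for all small $\tau$,

$$S+\eta\,m(\tau)\le C\tau P(A). \tag{4.5}$$

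*Step 5: the contradiction.* The second inequality in (4.4) and (4.5) give $P(A)\le C\beta(\tau)$ for small $\tau$. Now use the first inequality in (4.4), and the fractional isoperimetric inequality $|A|^{1-s/n}\le CP(A)$. We obtain

$$\eta\,m(\tau)\le C\tau\beta(\tau),\qquad m(\tau)^{1-s/n}\le C\beta(\tau). \tag{4.6}$$

By Fubini's theorem, $\int_0^T\beta\,d\tau\le CT^{1-s}m(T)$.

Integrating the first inequality in (4.6) over $(T/2,T)$ yields

$$m(T/2)\le C\eta^{-1}T^{1-s}m(T).$$

Hence $m(T)=o(T^n)$ as $T\to0$.

Let $t_j=T(1+2^{-j})/2$ and $y_j=m(t_j)/T^n$. Integrating the second inequality in (4.6) over $(t_{j+1},t_j)$ yields

$$y_{j+1}\le(C2^jy_j)^{n/(n-s)}.$$

For small $T$ the number $y_0$ is so small that this forces $y_j\to0$. Then $m(T/2)=0$, a contradiction. ∎

We now double the variables. Write $\mathcal C=B'_4\times(-4,4)$.

**Theorem 4.2.** *There is $\varepsilon=\varepsilon(n,s)>0$ with the following property. Let $E$ be a viscosity solution in $\mathcal C$ with $|h|\le1$, and suppose that*

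$$\mathcal C\cap\{x_n<-\varepsilon\}\subset E,\qquad \mathcal C\cap\{x_n>\varepsilon\}\subset E^c.$$

*Then $E$ agrees in $B_1'\times(-4,4)$ with the subgraph of a $2$-Lipschitz function.*

*Proof.* For $\xi\in B_4'$ let

$$u(\xi)=\max\{t:(\xi,t)\in\mathcal C\cap{\rm spt}\,E\},\qquad v(\xi)=\min\{t:(\xi,t)\in\mathcal C\cap{\rm spt}\,E^c\}.$$

Then $-\varepsilon\le v\le u\le\varepsilon$. The functions $u$ and $-v$ are upper semicontinuous, and the graphs of $u$ and $v$ lie in $\partial E$.

Set $\alpha=s(1-s)/4$ and $\omega(r)=r+r/(1+r^\alpha)$. Then $1\le\omega'\le2$, $|\omega''(r)|\le C/r$, and

$$2\omega(r)-\omega(2r)\ge cr^{1+\alpha}\qquad\text{for }r\le1. \tag{4.7}$$

Let $\psi(\xi)=(|\xi|-1)_+^2$ and $\ell_\eta(\xi,\zeta)=(|\xi-\zeta|^2+\psi(\xi)^2+\eta^2)^{1/2}$. We claim that, for every $\eta>0$,

$$u(\xi)-v(\zeta)\le\omega(\ell_\eta(\xi,\zeta))\qquad\text{for }\xi,\zeta\in\overline{B_3'}. \tag{4.8}$$

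Letting $\eta\to0$ then shows that $u=v$ in $B_1'$ and that this function is $2$-Lipschitz.

*Contact points.* Inequality (4.8) is strict for $\eta>2\varepsilon$. If the claim fails, then by continuity there is $\eta>0$ for which (4.8) holds, with equality at some pair $(x',y')$. Put

$$\ell=\ell_\eta(x',y'),\qquad x=(x',u(x')),\qquad y=(y',v(y')).$$

Then $\ell\le\omega(\ell)=x_n-y_n\le2\varepsilon$. For small $\varepsilon$ it follows that $|x'|,|y'|\le3/2$. Since $\psi(x')\le\ell$,

$$|\psi(x'+z')-\psi(x')|\le C(\ell^{1/2}|z'|+|z'|^2). \tag{4.9}$$

Freezing one variable in (4.8), we touch $u$ from above at $x'$, and $v$ from below at $y'$. The touching functions have bounded gradients, and Hessians bounded by $C/\ell$, within distance $c\ell$ of these points. So $E$ has an exterior tangent ball of radius $c\ell$ at $x$, and an interior one at $y$.

Take $\rho=\ell^{3/2}$. Lemma 3.2 and the viscosity inequalities give

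$$2\int_{Z^+\setminus B_\rho}K-2\int_{Z^-\setminus B_\rho}K=H_E^\rho(x)-H_E^\rho(y)\le2+C\ell^{(1-3s)/2}, \tag{4.10}$$

where

$$Z^+=\{z:x+z\notin E,\ y+z\in E\},\qquad Z^-=\{z:x+z\in E,\ y+z\notin E\}.$$

*The set $Z^-$ is thin.* Almost every $z\in Z^-\cap B_1$ satisfies

$$v(y'+z')-y_n\le z_n\le u(x'+z')-x_n.$$

By (4.8) and (4.9), this interval has length at most $C(\ell^{1/2}|z'|+|z'|^2)$. Hence

$$\int_{Z^-\setminus B_\rho}K\le C(1+\ell^{1/2}\rho^{-s})=C(1+\ell^{(1-3s)/2}). \tag{4.11}$$

*The set $Z^+$ is thick.* Let $a=x'-y'$ and

$$\mathcal P=\{(\xi,t):|\xi-x'|<\ell,\ u(\xi)<t<v(\xi-2a)+2\omega(\ell)\}.$$

For these $\xi$, (4.8) and (4.9) give $u(\xi)-v(\xi-2a)\le\omega(2\ell)+C\ell^{3/2}$. By (4.7), $|\mathcal P|\ge c\ell^{n+\alpha}$ if $\varepsilon$ is small. Also $\mathcal P\subset B_{C\ell}(x)$, by (4.8) and $v\le u$.

Almost every $q\in\mathcal P$ satisfies $q\notin E$ and $q-2(x-y)\in E$. If $q-(x-y)\in E$, then $q-x\in Z^+$. Otherwise $q-x-(x-y)\in Z^+$. Consequently $|Z^+\cap B_{C\ell}|\ge|\mathcal P|/2$. Since $|B_\rho|=C\ell^{3n/2}$ is of smaller order,

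$$\int_{Z^+\setminus B_\rho}K\ge c\ell^{\alpha-s}. \tag{4.12}$$

Together, (4.10)–(4.12) give $c\le\ell^{s-\alpha}+\ell^{(1-s)/2-\alpha}$. Both exponents are positive and $\ell\le2\varepsilon$, so this is false for small $\varepsilon$. ∎

## 5. The singular set

Throughout this section, $E$ is a weak solution in $\Omega$ with $|E|+P(E)<\infty$ and $|h|+|\nabla h|\le L$. For $d\in(0,1)$ let $\Omega_d=\{x:B_d(x)\subset\Omega\}$. The constants $c$, $C$ and $r_0$ depend only on $n,s,L,d$ and $P(E)$. Since $d$ is arbitrary, each result may also be used in $\Omega_{d/2}$.

Write $\mathbf y=(y,t)\in\mathbb R^{n+1}_+$. Let $U$ be the convolution of $\chi_E$ with the Poisson kernel $c\,t^s(|y|^2+t^2)^{-(n+s)/2}$. By [8], $U$ minimizes

$$\mathcal E(U)=\int t^{1-s}|\nabla U|^2\,d\mathbf y$$

among functions with trace $\chi_E$, and $\mathcal E(U)=c_0P(E)$ with $c_0=c_0(n,s)$. Put

$$\Theta(x,r)=r^{s-n}\int_{B_r^+(x)}t^{1-s}|\nabla U|^2\,d\mathbf y.$$

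**Lemma 5.1.** *For $x\in\Omega_d$ and $0<\rho<r<d$,*

$$\Theta(x,\rho)+2\int_{B_r^+(x)\setminus B_\rho^+(x)}t^{1-s}\frac{|(\mathbf y-x)\cdot\nabla U|^2}{|\mathbf y-x|^{n+2-s}}\,d\mathbf y\le\Theta(x,r)+Cr^s.$$

*In particular, $\Theta(x,\rho)\le C$ for $\rho<d/2$.*

*Proof.* Take $x=0$. Let $\Phi_\tau$ be the flow of $\phi(|\mathbf y|)\mathbf y$, where $\phi$ is a cutoff supported in $[0,d)$. This flow preserves $\{t=0\}$. By minimality,

$$\mathcal E(U\circ\Phi_\tau^{-1})\ge c_0P(\Phi_\tau E),$$

with equality at $\tau=0$. So the two derivatives at $\tau=0$ agree. With $\varrho=|\mathbf y|$, this reads

$$\int t^{1-s}\Big[\big((n-s)\phi+\varrho\phi'\big)|\nabla U|^2-2\varrho\phi'(\partial_\varrho U)^2\Big]d\mathbf y=c_0\int_E{\rm div}\big(h\phi(|y|)y\big)\,dy.$$

Let $\phi\to\chi_{[0,r)}$. The right-hand side is $O(r^n)$, so for almost every $r$

$$\partial_r\Theta\ge2r^{s-n}\int_{\{\varrho=r,\ t>0\}}t^{1-s}(\partial_\varrho U)^2\,d\mathcal H^n-Cr^{s-1}.$$

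Integration in $r$ finishes the proof. ∎

**Lemma 5.2.** *For $x\in\partial E\cap\Omega_d$, $r\le r_0$ and $\vartheta\in(0,1)$,*

$$|\{y\in B_r(x):{\rm dist}(y,\partial E)<\vartheta r\}|\le C\vartheta^sr^n, \tag{5.1}$$

$$\min\{|E\cap B_r(x)|,|B_r(x)\setminus E|\}\ge cr^n. \tag{5.2}$$

*Proof.* Density points of both $E$ and $E^c$ accumulate at $x$. By continuity there are balls $B_\rho(y)$, with $\rho$ and $|y-x|$ arbitrarily small, of which $E$ fills exactly one half. For such a ball, the trace Poincaré inequality

$$\inf_{a\in\mathbb R}\int_{B_\rho(y)}|\chi_E-a|^2\le C\rho^s\int_{B^+_{2\rho}(y)}t^{1-s}|\nabla U|^2$$

gives $\Theta(y,2\rho)\ge c$. Applying Lemma 5.1 and letting $y\to x$, we obtain $\Theta(x,r)\ge c$ for $r\le r_0$.

Together with the upper bound for $\Theta$, this shows that at most $C\vartheta^{s-n}$ disjoint balls of radius $\vartheta r$ can be centered in $\partial E\cap B_{2r}(x)$. This implies (5.1).

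Suppose now that $|E\cap B_r(x)|\le\epsilon r^n$. By (5.1) there is a point $p\in B_{r/4}(x)$ with $R={\rm dist}(p,\partial E)\ge cr$. If $\epsilon$ is small, then $B_R(p)\subset E^c$. This ball touches $\partial E$ at some $q\in B_{r/2}(x)$. For $\mu\in(0,1/2)$, Theorem 4.1 and Lemma 3.2 give

$$L\ge H_E(q)\ge r^{-s}\big(c\mu^{-s}-2\epsilon\mu^{-n-s}-C-C\mu^{1-s}\big),$$

where we used the truncation radius $\mu r$. This is impossible if first $\mu$ and then $\epsilon$ are chosen small. The same argument applies to $E^c$, and (5.2) follows. ∎

We measure how far $U$ is from being homogeneous by

$$W(x,r)=r^{-n-1}\int_{\{|\mathbf y-x|<8r,\ t>r\}}|(\mathbf y-x)\cdot\nabla U|^2\,d\mathbf y.$$

For $\gamma\le1/8$, $r\le d/16$ and $x\in\Omega_d$, Lemma 5.1 gives

$$\sum_{i\ge0}W(x,\gamma^ir)\le C. \tag{5.3}$$

**Lemma 5.3.** *For each $\gamma\in(0,1/8]$ there is $\delta\in(0,d/16)$ with the following property. If $x_0\in\partial E\cap\Omega_d$ and $r_E(x_0)<r\le\delta$, then the set*

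$$\{x\in B_r(x_0):W(x,r)\le\delta\}$$

*lies within distance $\gamma r$ of an affine subspace of dimension $n-2$.*

*Proof.* Otherwise there are counterexamples $x_k,r_k$ with $\delta=\delta_k\to0$. In each of them we can choose $n$ points of the set, each at distance at least $\gamma r_k$ from the affine hull of the preceding ones.

Let $E_k=(E-x_k)/r_k$. By (5.1), a subsequence converges in $L^1_{\rm loc}$ to a set $E_\infty$. The rescaled points converge to affinely independent points $p_1,\dots,p_n$, and the extensions converge in $C^1_{\rm loc}(\mathbb R^{n+1}_+)$ to the extension $U_\infty$ of $\chi_{E_\infty}$.

Each function $(\mathbf y-p_i)\cdot\nabla U_\infty$ vanishes on an open set, hence everywhere by analyticity. Thus $E_\infty$ is a cone with respect to every $p_i$. It is therefore invariant under translations along the hyperplane spanned by these points. So $E_\infty$ is empty, all of $\mathbb R^n$, or a half-space.

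By (5.2), $E_\infty$ is a half-space with $0$ on its boundary, and $\partial E_k$ approaches that boundary locally uniformly. For large $k$, Theorems 4.1 and 4.2 apply to a rotation of $E_k$. They give $r_E(x_k)\ge r_k$, a contradiction. ∎

**Proposition 5.1.** *Let $D\subset\Omega_d$ be bounded and let $\epsilon>0$. There is a constant $C'$ such that, for every $r\in(0,1)$, the set $\{x\in\partial E\cap D:r_E(x)<r\}$ can be covered by $C'r^{2-n-\epsilon}$ balls of radius $r$.*

*Proof.* Fix $\gamma\le1/8$ and take $\delta$ from Lemma 5.3. By (5.3), for each $x\in D$ the set

$$J(x)=\{i\ge0:W(x,\gamma^i\delta)>\delta\}$$

has at most $N$ elements, with $N$ independent of $x$.

Given $j$, divide $\{x\in\partial E\cap D:r_E(x)<\gamma^j\delta\}$ into classes according to $J=J(x)\cap[0,j)$. There are at most $(j+1)^N$ classes.

We cover each class successively by balls of radius $\gamma^i\delta$, $i=0,\dots,j$, centered in the class. If $i\in J$, a ball of generation $i$ is replaced by at most $C_n\gamma^{-n}$ balls of the next generation. If $i\notin J$, then $C_n\gamma^{2-n}$ balls suffice, by Lemma 5.3. Here $C_n$ depends only on $n$.

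The total number of balls of radius $\gamma^j\delta$ is at most

$$C(D,\delta)\,(j+1)^N\gamma^{-2N}(C_n\gamma^{2-n})^j.$$

Choosing $\gamma$ so that $C_n\le\gamma^{-\epsilon/2}$ proves the claim. ∎

## 6. Proof of the main results

*Proof of Theorem 1.3.* Let $\Sigma=\{x\in\partial E\cap\Omega:r_E(x)=0\}$. This set is relatively closed, since $r_E$ is continuous. After localization, Proposition 5.1 gives the bound on its dimension. ∎

*Proof of Theorem 1.2.* A pointwise solution is a weak solution by (2.1), the Gauss–Green formula and dominated convergence.

Conversely, let $E$ be a weak solution. It is a viscosity solution by Theorem 4.1. Localize, and fix $D\Subset\Omega$ and $\epsilon<1-s$.

By Proposition 5.1, the set $\{x\in\partial E\cap D:2^{-j}<r_E(x)\le2^{1-j}\}$ is covered by $C2^{j(n-2+\epsilon)}$ balls of radius $2^{-j}/10$ centered in it. Lemma 3.4 applies to these balls for all large $j$. The part of $\partial E\cap D$ on which $r_E$ is bounded below is covered by finitely many balls to which Lemma 3.4 applies. Finally, $\mathcal H^{n-1}(\Sigma)=0$ by Theorem 1.3. Hence

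$$\int_{\partial E\cap D}(1+M_E)\,d\mathcal H^{n-1}\le C+C\sum_j2^{j(n-2+\epsilon)}2^{-j(n-1-s)}<\infty. \tag{6.1}$$

In particular, $E$ has locally finite perimeter in $\Omega$. Since $\partial E$ is locally a Lipschitz graph outside $\Sigma$, it agrees with $\partial^*E$ in $\Omega$ up to an $\mathcal H^{n-1}$-null set.

By dominated convergence, $N_\delta\to H_E$ in $L^1(\partial E\cap D)$. Now (2.1) gives

$$\int_{\partial^*E}(H_E-h)\,X\cdot\nu\,d\mathcal H^{n-1}=0$$

for every test field $X$. Thus $H_E=h$ almost everywhere on $\partial^*E\cap\Omega$. ∎

*Proof of Theorem 1.1.* Since $\Omega=\mathbb R^n$ and $h=\lambda$, estimate (5.2) holds uniformly on $\partial E$. As $|E|<\infty$, it follows that $\partial E$ is bounded, and so is $E$. By (6.1) and Theorem 1.2,

$$\mathcal H^{n-1}(\partial E)<\infty,\qquad\int_{\partial E}|N_\delta-\lambda|\,d\mathcal H^{n-1}\to0\quad\text{as }\delta\to0. \tag{6.2}$$

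Represent $E$ by the open set $\mathbb R^n\setminus{\rm spt}\,E^c$. For almost every $x'$, the vertical slice $E_{x'}$ is a finite union of disjoint open intervals $I=(a_I,b_I)$, whose endpoints correspond to points of $\partial E$. Let $m_I$ be the midpoint of $I$, and put $m(x)=m_I$ when $x_n\in I$. The function $m$ is bounded on $E$.

Define

$$\Gamma_\delta=\int_Em\,\partial_nN_\delta\,dx=\int\sum_Im_I\big(N_\delta(x',b_I)-N_\delta(x',a_I)\big)\,dx'.$$

The projection $x\mapsto x'$ is $1$-Lipschitz, so the area formula gives

$$|\Gamma_\delta|\le\|m\|_\infty\int_{\partial E}|N_\delta-\lambda|\,d\mathcal H^{n-1}.$$

By (6.2), $\Gamma_\delta\to0$.

On the other hand, let $\kappa_\delta=-\partial_nK_\delta$. Then $\partial_nN_\delta=2\kappa_\delta*\chi_E$, and $\kappa_\delta$ is odd in the last variable and even in the others. Therefore

$$\begin{aligned}\Gamma_\delta&=\int_E\int_E(m(x)-m(y))\,\kappa_\delta(x-y)\,dy\,dx\\&=\iint\sum_{I,J}\int_0^\infty\kappa_\delta(x'-y',t)\,(m_I-m_J)\big(g_{IJ}(t)-g_{IJ}(-t)\big)\,dt\,dx'\,dy'.\end{aligned}$$

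Here $I$ and $J$ run over the components of $E_{x'}$ and $E_{y'}$, and $g_{IJ}(t)=|I\cap(J+t)|$.

The function $g_{IJ}$ is nonzero, compactly supported, and a nonincreasing function of $|t-(m_I-m_J)|$. Hence the integrand is nonnegative. It vanishes identically in $t$ only if $m_I=m_J$.

For $t>0$, the kernel $\kappa_\delta$ is positive and increases as $\delta$ decreases. Since $\Gamma_\delta\to0$, we conclude that $\Gamma_\delta=0$ for every $\delta$. So $m$ is constant almost everywhere in $E$.

Place the barycenter of $E$ at the origin. We have shown that almost every nonempty vertical slice of $E$ is a single interval centered on $\{x_n=0\}$. The same holds in every direction, because the equation is invariant under rotations. Thus $E$ is invariant under all reflections fixing the origin, and is therefore radial. A radial set whose slices are centered intervals is a ball. ∎
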